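\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmks}[thm]{Remarks}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[A limit law for random Dirichlet polynomials]{A limit law for the maximum of Dirichlet polynomials with random multiplicative coefficients}
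\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X(n)$ be a Steinhaus random multiplicative function and let
\[
D_N(t)=\frac1{\sqrt N}\sum_{n\le N}X(n)n^{it}.
\]
For fixed $C>0$ we prove an asymptotic formula for $\sup_{|t|\le N^C}|D_N(t)|$ and show that its fluctuations follow the Gumbel law, with explicit centring and scaling. Given a zero-free half-plane for $\zeta$, as recently announced, the same holds for $\sup_{|t|\le T}|D_N(t)|$ whenever $(\log\log N)^9\ll\log T=o((\log N/\log\log N)^2)$. This sharpens and extends a theorem of Benatar and Nishry.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Set-up and the main result}

Let $(X(p))_p$ be independent random variables, uniform on the unit circle, and extend $X$ to a completely multiplicative function. We consider
\[
D_N(t)=\frac1{\sqrt N}\sum_{n\le N}X(n)n^{it},\qquad \cS=\cS(N,T)=\sup_{|t|\le T}|D_N(t)|,
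\]
where $N\to\infty$ through the integers and $T=T(N)$. Write $\log_j$ for the $j$-fold logarithm. For $(\log_2N)^9\le\log T\le(\log N)^{1+\gamma}$, with $\gamma<1$ fixed, Benatar and Nishry \cite[Theorem 1.1]{BN} proved that
\begin{equation}\label{BN}
\exp\Big(\frac{B\sqrt{\log T}}{(\log_2N)^2}\Big)\ll\cS\ll\exp\Big((\tfrac32+\eps)\sqrt{\log T\log_2N}\Big)
\end{equation}
with probability $1-o(1)$. We shall determine $\cS$ itself asymptotically, together with the law of its fluctuations. We work in the larger range
\begin{equation}\label{range}
\log T\gg(\log_2N)^9,\qquad \log T=o\big((\log N/\log_2N)^2\big).
\end{equation}

The answer is expressed through a saddle point. For real $k\ge1$ let $\tau_k(n)$ be the coefficients of $\zeta(s)^k$, and put
\begin{equation}\label{Mdef}
\Phi(k,a)=\log\sum_{n\ge1}\frac{\tau_k(n)^2}{n^{1+a}},\qquad
\cM=\min_{k\ge1,\ a>0}N^{a/2}\big(Te^{\Phi(k,a)}\big)^{1/2k}.
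\end{equation}
Fix a minimising pair $(k,a)$ and set $\sigma=(1+a)/2$,
\[
b=e^{-\Phi(k,a)}\sum_{m,n\ge1}\frac{\Lambda(m)(\log m)\tau_k(n)\tau_k(mn)}{(mn)^{1+a}},\qquad
v=\log\frac{\log N}{\sqrt{\log T}\,\log_2T}.
\]
In the range \eqref{range} we have $v\to\infty$, and Lemma \ref{saddle} gives
\[
k\sim\sqrt{(\log T)/v},\qquad a\sim k/\log N,\qquad b\sim(\log N)^2/k.
\]
When $T$ exceeds every power of $N$ we use the quasi-Riemann hypothesis:
\begin{equation}\tag{Z}\label{Zhyp}
\text{there is a $\theta<1$ such that $\zeta(s)\ne0$ for $\Re s>\theta$.}
\end{equation}
Proofs of \eqref{Zhyp} have recently been given by OpenAI \cite{OA}, with $\theta=7/8$, and by Ji \cite{Ji}, with $\theta=599/600$. As these are preprints, we keep track of where \eqref{Zhyp} is used.

\begin{thm}\label{main}
Let $T$ satisfy \eqref{range}. Assume either that $T\le N^C$ for a fixed $C$, or that \eqref{Zhyp} holds. Then for every real $x$,
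\begin{equation}\label{gumbel}
\Pp\bigg(2k\log\frac{\sigma\sqrt{2\pi b}\;\cS}{\cM}+\log\big(\pi a\sqrt{2v}\big)-\frac13\le x\bigg)\longrightarrow\exp(-e^{-x}).
\end{equation}
In particular, with probability $1-o(1)$,
\begin{equation}\label{asymp}
\cS=(1+o(1))\sqrt{\frac{2k}{\pi}}\,\frac{\cM}{\log N}.
\end{equation}
\end{thm}

Thus, by \cite{OA} or \cite{Ji}, the limit law holds throughout \eqref{range}. Without \eqref{Zhyp} we still have the following result in the whole range.

\begin{thm}\label{second}
Let $T$ satisfy \eqref{range}. With probability $1-o(1)$,
\[
\log\cS=\log\bigg(\sqrt{\frac{2k}{\pi}}\,\frac{\cM}{\log N}\bigg)+o(1)+O\bigg((\log T)^{5/4}\Big(\frac{\log_2N}{\log N}\Big)^{3/2}\bigg).
\]
In particular \eqref{asymp} holds for $\log T\le(\log N)^{6/5-\eps}$.
\end{thm}

\begin{rmks}\
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Let $\gamma_0$ be Euler's constant. We show in Lemma \ref{saddle} that
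\begin{equation}\label{logM}
(\log\cM)^2=\log T\,\Big(\log\frac{e^{1-\gamma_0}\log N}{2k\log k}+o(1)\Big).
\end{equation}
Hence $\log\cS\sim\sqrt{v\log T}$ in probability throughout \eqref{range}. For $T=N^C$ with $C$ fixed we get, with probability $1-o(1)$,
\[
\log\cS=\sqrt{\tfrac12\log T\,\big(\log_2N-\log_3N-\log 2C+2-2\gamma_0+o(1)\big)}.
\]
Theorem \ref{main} is much finer than this: it describes $\log\cS$ on the scale $1/k$, which tends to zero.
\item The upper limit in \eqref{range} is where $v$ ceases to be large, and primes of size $(\log T)^{O(1)}$ begin to carry a positive share of the variance. We prove nothing beyond that point. The lower limit is the one in \cite{BN}, and we have not tried to reduce it.
\end{enumerate}
\end{rmks}

\subsection{Background and related results}

Xu and Yang \cite{XY} improved the lower bound in \eqref{BN} by the resonance method. They obtained $\cS\ge\exp\sqrt{(1-\delta)\log T/\log_2T}$ for every realisation of $X$, provided that $N^{2/\delta}\le T\le\exp((\log N)^{1+\gamma})$. Upper bounds for $\cS$ come from high moments of $D_N(0)$, for which see Granville and Soundararajan \cite{GS} and Harper \cite{Ha}. The order of magnitude of $\log\cS$ found above for $T=N^C$ is the one conjectured for $\zeta$ by Farmer, Gonek and Hughes \cite{FGH}. Aymone, Heap and Zhao \cite{AHZ} found the size conjectured there for the maximum of independent copies of a weighted sum. Aymone \cite{Ay} bounds the supremum of $\sum_pX(p)p^{-s}$ on a fixed line to the right of $1/2$.

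The closest limit law known to us is due to Ouimet \cite{Ou}. It is a Gumbel law for the maxima of $\zeta$ and of a random Euler product near the critical line, over intervals whose length is a power of the logarithm of the height. Like that work, we use exponential tilting and factorial moments. Here, however, the intervals are exponentially longer, the order $k$ of the tilt is unbounded, and the object is a sharply truncated sum.

We first show that the large values of $D_N$ are governed by the highest peaks of the Euler product on the line $\Re s=\sigma$. We then show that, conditionally on the small primes, the number of these peaks is asymptotically Poisson. The main arithmetic task is to exclude shifts $u$ with $p^{iu}$ close to $1$ for most of the relevant primes, since they would make the peaks cluster.

\subsection{Notation}
We put $L=\log N$ and $\ell=\log L$, and $N$ is always large. The letter $p$ denotes a prime and $e(x)=e^{2\pi ix}$. Positive constants $c$ may change from line to line. Implied constants may depend on fixed quantities such as $C$, $x$ and the order $r$ of a moment. A quantity is \emph{negligible} if it is $O_A(k^{-A})$ for every $A$. We use freely the mean value theorem for Dirichlet polynomials \cite[Theorem 9.1]{IK} and Hoeffding's inequality.

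\section{Some Euler products and prime sums}

\subsection{The saddle point}

Almost surely the product
\[
F(s)=\prod_p(1-X(p)p^{-s})^{-1},\qquad \log F(s)=\sum_p\sum_{j\ge1}\frac{X(p)^j}{jp^{js}},
\]
converges locally uniformly in $\Re s>1/2$. Its law is invariant under vertical shifts. For the moment let $k\ge1$ and $a>0$ be arbitrary, with $\sigma=(1+a)/2$. Writing $c_n(r)=\binom{k+n-1}{n}r^n$, we have
\[
\E|F(\sigma)|^{2k}=e^{\Phi}=\prod_pE(p^{-\sigma}),\qquad E(r)=\E|1-rX(2)|^{-2k}=\sum_{n\ge0}c_n(r)^2.
\]
Define $d\Q=e^{-\Phi}|F(\sigma)|^{2k}d\Pp$. The $X(p)$ remain independent under $\Q$, and with $r=p^{-\sigma}$,
\[
m_{p,j}:=\E_\Q X(p)^j=E(r)^{-1}\sum_{n\ge0}c_n(r)c_{n+j}(r).
\]
The ratio $c_{n+1}/c_n=r(k+n)/(n+1)$ is non-increasing in $n$. Hence $c_{n+j}\le c_nc_j$, and
\begin{equation}\label{mbound}
0\le m_{p,j}\le1,\qquad m_{p,j}\le c_j(p^{-\sigma})\le(kp^{-\sigma})^j.
\end{equation}
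Finally let $\mu(s)=\E_\Q\log F(s)$ and $\mu_j=a^j\mu^{(j)}(\sigma)$. These derivatives are real, and $b=\mu''(\sigma)$.

\begin{lem}\label{saddle}
The minimum in \eqref{Mdef} is attained, and \eqref{logM} holds. At a minimising pair we have
\begin{gather}
k\sim\sqrt{(\log T)/v},\qquad a\sim k/L,\qquad \log\frac1{a\log k}\sim\log\frac1{a\ell}\sim v,\label{sizes}\\
\mu_j\sim(-1)^j(j-1)!\,k\qquad(1\le j\le4).\label{muj}
\end{gather}
Moreover, with $V=\mu(\sigma)$,
\begin{equation}\label{saddleeq}
\mu'(\sigma)=-L,\qquad 2kV=\log T+\Phi,\qquad \cM=N^{a/2}e^V.
\end{equation}
\end{lem}

\begin{proof}
Suppose first only that $k\to\infty$ and $a\log k\to0$. We always have $\log E(p^{-\sigma})\ll kp^{-1/2}$, while for $p>4k^2$,
\[
\log E(p^{-\sigma})=k^2p^{-1-a}+O(k^4p^{-2}),\qquad m_{p,1}=kp^{-\sigma}+O(k^3p^{-3/2}).
\]
Together with \eqref{mbound} and the prime number theorem, this gives
\begin{gather*}
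\Phi=k^2\sum_{p>4k^2}p^{-1-a}+O\Big(\frac{k^2}{\log k}\Big)=k^2\Big(\log\frac1{2a\log k}-\gamma_0+o(1)\Big),\\
(-1)^j\mu^{(j)}(\sigma)=k\sum_p\frac{(\log p)^j}{p^{1+a}}+O(k\log^jk)\sim(j-1)!\,ka^{-j}\qquad(j\ge1).
\end{gather*}
We have to minimise $aL/2+(\log T+\Phi)/2k$. This is convex in $a$, with derivative $(L+\mu'(\sigma))/2$. Let $k_0=\sqrt{(\log T)/v}$. For $k_0/3\le k\le\sqrt{\log T}$, the minimum in $a$ therefore occurs at some $a\sim k/L$, and it equals
\[
\frac{\log T}{2k}+\frac k2\big(w(k)+o(1)\big),\qquad w(k)=\log\frac{e^{1-\gamma_0}L}{2k\log k}=v+O(\log v).
\]
The least such value is $\sim\sqrt{v\log T}$, and it requires $k\sim k_0$. Smaller $k$ give at least $\frac32\sqrt{v\log T}$. Larger $k$ give at least $(\frac12+o(1))v\sqrt{\log T}$, because $\Phi/2k$ is non-decreasing in $k$.

Since $w(k)=w(k_0)+o(1)$ for $k\sim k_0$, we obtain \eqref{logM}, \eqref{sizes} and \eqref{muj}. For the last relation in \eqref{sizes}, note that either $\log k\asymp\ell$ or $v\asymp\ell$. As $\partial_k\Phi=2V$, the vanishing of the two partial derivatives gives \eqref{saddleeq}.
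\end{proof}

From now on $(k,a)$ is the minimising pair. We record that $v\le\ell$ and $\ell^4\ll k\le L$, and we set
\[
\omega=v^{1/4},\qquad P=k^\omega,\qquad K=L^\omega,\qquad U=L^{40}.
\]
Thus $1/P$ is negligible, $a\log P\to0$ and $\log K\le\ell^{5/4}$.

\subsection{Two-point estimates}

The dependence between two points at distance $u$ will be measured by
\[
H(u)=e^{-\Phi}\,\E|F(\sigma)F(\sigma+iu)|^k\le1.
\]

\subsubsection{Preliminaries}

\begin{lem}\label{affinity}
We have $H(u)\le e^{-c\Delta(u)}$, where
\[
\Delta(u)=\sum_{p>k}\min(kp^{-\sigma},k^2p^{-2\sigma})\,(1-\cos(u\log p)).
\]
\end{lem}

\begin{proof}
Each Euler factor of $H(u)$ is at most $1$, by Cauchy--Schwarz. Let $p>k$, $r=p^{-\sigma}$ and $y=|\cos(\frac12u\log p)|$. After a rotation, the numerator of the factor at $p$ is
\[
\E\big|(1-ryX(p))^2+r^2(1-y^2)X(p)^2\big|^{-k}\le E(ry)\exp\big(O(kr^2(1-y^2))\big).
\]
Now $rE'(r)/2E(r)$ is the mean of the distribution with weights proportional to $c_n(r)^2$. This mean is at least $c_1^2/(1+c_1^2)$. It is also at least $\lfloor kr\rfloor/2$, since $c_n$ is non-decreasing for $n\le kr$. So it is $\gg\min(kr,k^2r^2)$, and integration gives
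\[
\log E(r)-\log E(ry)\gg\min(kr,k^2r^2)(1-y^2).
\]
The lemma follows, because $kr^2=o(\min(kr,k^2r^2))$ and $2(1-y^2)=1-\cos(u\log p)$.
\end{proof}

We use two classical facts about the zeros $\rho$ of $\zeta$, both stated in \cite[Section 1]{Fo}. The first is the Vinogradov--Korobov region
\begin{equation}\label{VK}
1-\Re\rho\gg(\log|\Im\rho|)^{-2/3}(\log_2|\Im\rho|)^{-1/3}.
\end{equation}
The second is that for $\delta\le1/10$ there are $O(Y^{58.05\delta^{3/2}}\log^{15}Y)$ zeros with $\Re\rho\ge1-\delta$ and $|\Im\rho|\le Y$.

Let $\cB(\delta)$ be the set of $u\in[-T^2,T^2]$ such that either $|u|\le K$, or $|u-\Im\rho|\le K+2$ for some zero with $\Re\rho>1-\delta$. Then
\begin{equation}\label{Bsize}
|\cB(\delta)|\ll KL^{30}T^{120\delta^{3/2}}.
\end{equation}
We write $\cB=\cB(\omega^{-1/2})$, so that $|\cB|\le T^{o(1)}$.

Suppose that $1/L\le\delta\le1/10$, $|u|\le T^2$, and $\zeta$ has no zeros with $\Re s>1-\delta$ and $|\Im s-u|\le K+2$. Then
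\[
\frac{\zeta'}{\zeta}(s)+\frac1{s-1}\ll\delta^{-1}\log(|u|+K)\qquad(\Re s\ge1-\delta/2,\ |\Im s-u|\le K+1).
\]
Apply Perron's formula at a height in $[K-1,K+1]$ that avoids the pole, and move the contour to real part $1-\delta/2$. This gives
\[
\sum_{p\le y}\frac{\log p}{p^{iu}}=\frac{y^{1-iu}}{1-iu}+O\Big(\frac{y^{1-\delta/2}}{\delta}\log^2(|u|+K)+\frac yK(\log^2y+L^3)\Big).
\]
By partial summation, for $Y\ge2$ and $0\le j\le4$,
\begin{equation}\label{primesum}
\sum_{p>Y}\frac{(a\log p)^j}{p^{1+a+iu}}=\int_{a\log Y}^\infty y^{j-1}e^{-y-iuy/a}\,dy+O\Big(\frac{\log^2(|u|+K)}{\delta^2Y^{\delta/2}}+\frac{L^4}K\Big).
\end{equation}
When $|u|\ge K$ the integral is $O(1/K)$.

\begin{lem}\label{basic}
a) If $|u|\le K$, then $\Delta(u)\gg k^2\min(1,u^2/a^2)$.

b) If $|u|\le T^2$ and $u\notin\cB$, then $\sum_{p>P}(a\log p)^jp^{-1-a-iu}$ is negligible for $0\le j\le4$.

c) The mean value of $H(u)^{1/k}$ on any interval of length $U$ is $O(L^{-20})$.
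\end{lem}

\begin{proof}
a) For $|u|\le a$, use the primes in $(e^{1/a},e^{2/a}]$. For $a\le|u|\le K$, the region \eqref{VK} allows $\delta=\ell^{-9/10}$ in \eqref{primesum}. Taking $Y=e^{1/a}\ge L$, we get
\[
k^{-2}\Delta(u)\ge\int_1^\infty(1-\cos(uy/a))e^{-y}\,\frac{dy}y-o(1)\gg1.
\]

b) Apply \eqref{primesum} with $Y=P$ and $\delta=\omega^{-1/2}$, noting that $\log T\le k^3$.

c) The mean square of $\sum_{L^{20}<p\le L^{40}}p^{-1-iu}$ on such an interval is $O(L^{-20})$. As $a\ell\to0$, it follows that $\Delta(u)\gg k^2$ outside a subset of relative measure $O(L^{-20})$. Where $\Delta(u)\gg k^2$ we have $H(u)^{1/k}\le e^{-ck}\le L^{-20}$.
\end{proof}

\subsubsection{Excluding near-periods}

The next lemma is Vinogradov's bilinear estimate (compare \cite[Section 8.5]{IK}). We include a proof because the saving will be tiny, so that no constant factor may be lost.

\begin{lem}\label{vino}
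Let $M$ be an integer, $M^4\le\xi\le M^6$, $|u|=\xi^\theta$ and $n=\lceil3\theta\rceil$. If $\theta$ is sufficiently large and $\log M\ge10^5n\log n$, then
\[
\Big|M^{-2}\sum_{1\le y,z\le M}(\xi+yz)^{iu}\Big|\le\exp(-cn^{-2}\log M)+O(1/M).
\]
\end{lem}

\begin{proof}
Put $\alpha_j=(-1)^{j-1}u/(2\pi j\xi^j)$. By Taylor's theorem, up to an error $O(1/M)$ the left side is the modulus of $\Omega=M^{-2}\sum_{y,z}e(\sum_{j\le n}\alpha_jy^jz^j)$.

Let $s=5n^2$, and let $J_{s,n}(M)$ count the solutions in $[1,M]^{2s}$ of $\sum_{i\le s}(y_i^j-z_i^j)=0$, $1\le j\le n$. For large $n$, Ford's form of Vinogradov's mean value theorem \cite[Theorem 3]{Fo} gives
\[
J_{s,n}(M)\le n^{3n^3}M^{2s-n(n+1)/2+n^2/10^4}.
\]
Apply H\"older's inequality with exponent $2s$ twice, and bound the number of solutions of each inhomogeneous system by $J_{s,n}(M)$. With $A_j=sM^j$, this yields
\[
|\Omega|^{4s^2}\le\frac{J_{s,n}(M)^2}{M^{4s}}\prod_{j\le n}\sum_{|m|\le A_j}\Big|\sum_{|m'|\le A_j}e(\alpha_jmm')\Big|\le n^{7n^3}M^{2n^2/10^4}\prod_{j\le n}\vartheta_j,
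\]
where $\vartheta_j\le1$ is the $j$-th double sum divided by $(2A_j+1)^2$.

Write $\xi=M^\lambda$, and consider the $j$ with $\theta\lambda/(\lambda-1.2)\le j\le\theta\lambda/(\lambda-1.8)$. There are at least $0.09\,\theta$ of them, all in $[\theta,2\theta]$, and they satisfy $M^{-1.8j}\le2\pi j|\alpha_j|\le M^{-1.2j}$. For these $j$ we have $|\alpha_j|A_j\le1/2$, and therefore
\[
\vartheta_j\le M^{-j}+\frac{1+\log A_j}{|\alpha_j|M^{2j}}\le M^{-j/10}.
\]
So $\prod\vartheta_j\le M^{-9n^2/10^4}$, and $|\Omega|^{100n^4}\le M^{-n^2/2000}$.
\end{proof}

\begin{prop}\label{periods}
Fix $\alpha>0$ and put
\[
\cI_\alpha=\int_{u\in\cB,\ |u|>a}H(u)^\alpha\,du,\qquad \Theta=(a\ell)^{3/2}\log T+\ell^2.
\]
Then $\cI_\alpha\le e^{O(\Theta)}$. If $T\le N^C$, or if \eqref{Zhyp} holds, then $\cI_\alpha\ll_AL^{-A}$ for every $A$.
\end{prop}

\begin{proof}
The range $a<|u|\le K$ contributes $O(Ke^{-ck^2})$, by Lemma \ref{basic}a. Under \eqref{Zhyp} we have $\cB=[-K,K]$ for large $N$, so that case is finished.

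In general let $\cB'=\cB(20\sqrt{a\ell})$ and $\cB''=\cB(20a\ell)$. By \eqref{Bsize} and \eqref{sizes},
\[
|\cB'|\le e^{o(k^2)},\qquad|\cB''|\le e^{O(\Theta)}.
\]
Outside $\cB'$, formula \eqref{primesum} with $\log Y=\sqrt{\ell/a}$ gives $\Delta(u)\gg k^2v\gg\log T$. Outside $\cB''$, the same formula with $\log Y=1/a$ gives $\Delta(u)\gg k^2$. Hence $\cB\setminus\cB'$ and $\cB'\setminus\cB''$ together contribute $O(e^{-ck^2})$. This proves the first claim.

Now let $T\le N^C$. Then $v\asymp\ell$, $ak\ell\ll1$ and $\Theta\ll k^{1/2}\ell$. It suffices to prove that
\begin{equation}\label{goal}
\Delta(u)\gg k^{1/2}\ell^{3/2}\qquad(u\in\cB'',\ |u|>K).
\end{equation}
For such $u$, the region \eqref{VK} and the bound $1/a\ge L^{1/3}$ show that $\log|u|\ge a^{-7/5}$. Let $B$ be a large constant depending on $C$, and set
\[
M=\lceil e^{B/a}\rceil,\qquad q=\prod_{p\le k\ell}p\le M,\qquad \varpi=\sum_{p>k\ell}\frac{1-\cos(u\log p)}{p^{1+a}}.
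\]
Give the positive integers $m$ coprime to $q$ probability weights $\pi_m$ proportional to $m^{-1-a}$. The Euler product shows that $|\sum\pi_mm^{iu}|\ge e^{-2\varpi}$. So for some $w$ with $|w|=1$,
\[
\sum_m\pi_m\big(1-\Re(wm^{iu})\big)\le2\varpi.
\]
The normalising sum is $\ll\varphi(q)/(qa)$, and so the integers $m\in[M^5,M^6]$ have total weight $\gg1$. For these $m$ and $1\le y,z\le M$ we have $\pi_{m+qyz}\ge\pi_m/4$. Averaging over $y$ and $z$, we find one such $m$ with
\[
\Big|M^{-2}\sum_{y,z\le M}(m/q+yz)^{iu}\Big|\ge1-O(\varpi).
\]
Apply Lemma \ref{vino} with $\xi=m/q$. Here $\theta\gg a^{-2/5}$ is large. If $B$ is large enough, then $n\le2\log T/\log M\le k$ and $\log M\ge10^5k\ell$. We conclude that $\varpi\gg\min(1,k^{-2}\log M)\gg\ell/k$. Since $\Delta(u)\ge k\sqrt{k\ell}\,\varpi$, this proves \eqref{goal}.
\end{proof}

\subsection{A law of large numbers for the small primes}

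Let
\[
W(t)=\prod_{p\le P}\frac{|1-X(p)p^{-\sigma-it}|^{-2k}}{E(p^{-\sigma})},\qquad\text{so that }\E W(t)=1.
\]
In the next proof we truncate a Taylor series and control the remainder by high moments, in the spirit of Soundararajan \cite{So} and Harper \cite{Ha2}.

\begin{lem}\label{lln}
We have $\E W(t)W(t')\le T^{o(1)}$ for all $t,t'$. If $T_*\ge T$, then
\[
\frac1{2T_*}\int_{-T_*}^{T_*}W(t)\,dt\longrightarrow1\qquad\text{in }L^2(\Pp).
\]
\end{lem}

\begin{proof}
We have $\E W(t)W(t')=\Gamma(t-t',1)$, where
\[
\Gamma(u,z)=\prod_{p\le P}\sum_{j\in\Z}m_{p,|j|}^2z^{|j|}p^{iju}.
\]
Let $|z|\le3/2$. By \eqref{mbound}, each factor has modulus at most $\exp(O(kp^{-1/2}))$. For $p>4k^2$ the factor equals $1+2zm_{p,1}^2\cos(u\log p)+O(k^4p^{-2})$. Therefore
\begin{equation}\label{Gammabound}
|\Gamma(u,z)|\le\exp\Big(3|Q(u)|+O\Big(\frac{k^2}{\log k}\Big)\Big),\qquad Q(u)=\sum_{4k^2<p\le P}m_{p,1}^2p^{iu}.
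\end{equation}
Since $m_{p,1}^2\le k^2/p$, we have $|Q(u)|\ll k^2\log\omega=o(\log T)$. This is the first claim.

Let $J=\lfloor\log T/(10\log P)\rfloor\asymp v^{3/4}k^2/\log k$. Let $\Gamma^*(u)$ be the Taylor polynomial of $\Gamma(u,z)$ in $z$ of degree $J$, evaluated at $z=1$. It consists of the constant $1$ and of terms $(m/n)^{iu}$ with $m\ne n$ and $mn\le T^{1/10}$, whose coefficients are non-negative and have sum at most $T^{o(1)}$. Hence the average of $\Gamma^*(t-t')$ over $[-T_*,T_*]^2$ is $1+o(1)$. By \eqref{Gammabound} and Cauchy's estimates,
\[
|\Gamma(u,1)-\Gamma^*(u)|\ll(2/3)^Je^{3|Q(u)|+o(J)}.
\]
It remains to show that the mean of $e^{3|Q(u)|}$ on $[-2T_*,2T_*]$ is $O(e^{3J/100})$.

Let $y\ge J/100$ and $P_y=4k^2\exp(y\log k/2k^2)$. By Mertens' theorem, the primes up to $P_y$ contribute at most $y/2$ to $|Q(u)|$. As $P^J\le T$, the $2J$-th moment of the rest of $Q$ is $\ll J!\,(\sum_{p>P_y}k^4p^{-2})^J$. The proportion of $u$ with $|Q(u)|>y$ is therefore
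\[
\ll\bigg(\frac{O(Jk^4)}{y^2P_y\log k}\bigg)^J\le\exp\Big(-\frac{yJ\log k}{2k^2}\Big)\le e^{-4y},
\]
where we used $J\log k/k^2\to\infty$. Integration over $y$ completes the proof.
\end{proof}

\section{Proof of the main result}

We normalise the Euler product and its logarithmic derivatives by
\begin{gather*}
G(t)=a^{1/2k}e^{-V}F(\sigma+it),\qquad \eta(t)=2k\log|G(t)|,\\
Z_j(t)=a^j(\log F)^{(j)}(\sigma+it)-\mu_j,\qquad R(t)=\max_{1\le j\le4}|Z_j(t)|.
\end{gather*}
By \eqref{saddleeq},
\begin{equation}\label{tilt}
e^{\eta(0)}\,d\Pp=\frac aT\,d\Q,\qquad \E|G(t)G(t')|^k=\frac aTH(t-t').
\end{equation}
Note also that $\eta'=-2k\Im Z_1/a$.

Let $S(t)=\sigma\sqrt{2\pi b}\,a^{1/2k}D_N(-t)/\cM$. Theorem \ref{main} is the assertion that
\begin{equation}\label{target}
\Pp\Big(\sup_{|t|\le T}2k\log|S(t)|\le y\Big)\to\exp(-e^{-x}),\qquad y=x+\tfrac13-\log(\pi\sqrt{2v}).
\end{equation}
Throughout, $x$ is fixed and $y$ is related to it in this way. In particular $|y|\le\frac12\log k$.

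\subsection{Reduction to the peaks of the Euler product}

Put $\iota=\log(1+1/N)$, and let $\kappa(u)=(e^{\iota s}-1)/(\iota s^2)$ with $s=\sigma+iu$. Averaging Perron's formula over the cut-offs $Ne^w$, $0<w<\iota$, gives
\begin{equation}\label{perron}
S(t)=\sigma\sqrt{\frac b{2\pi}}\int_\R G(t+u)N^{iu}\kappa(u)\,du.
\end{equation}
Indeed, this is clear if $F$ is replaced by a long finite Euler product. Those products converge to $F$ in $L^2(\Pp)$, uniformly on the line, so \eqref{perron} holds almost surely for all $t$. We have
\[
|\kappa(u)|\le\frac{1+1/N}\sigma,\qquad \kappa(u)\ll\kappa^*(u):=\min\Big(\frac1{1+|u|},\frac N{1+u^2}\Big),\qquad\int_\R\kappa^*\ll L.
\]

\subsubsection{Regular points}

\begin{definition}
Let $u_0=ak^{-1/3}$. A point $u$ is \emph{high} if $|G(u)|\ge L^{-4}$. A point $t$ is \emph{regular} if the following hold, with $I=[t-4U,t+4U]$.
\begin{enumerate}[label=(R\arabic*)]
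\item $|a^j(\log F)^{(j)}(\sigma+iu)|\le k\ell$ for all $u\in I$ and $1\le j\le5$.
\item $R(u)\le k^{2/3}$ at every high point $u\in I$.
\item Any two high points of $I$ are at distance less than $u_0$.
\item $\int_{|u|>U}|G(t+u)|\kappa^*(u)\,du\le L^{-3}$.
\end{enumerate}
\end{definition}

\begin{lem}\label{regular}
The probability that $[0,1]$ contains an irregular point is $O(e^{-k}/T)$. Furthermore, for some absolute $c_0>0$, the following event $\cG$ has a complement of negligible probability: every $t\in[-2T,2T]$ is regular and satisfies
\begin{equation}\label{G2}
\eta(t)+c_0R(t)^2\le(\log k)^{3/2},
\end{equation}
and there is no high point within $3U$ of $\pm T$.
\end{lem}

\begin{proof}
For $1\le j\le6$, the variable $f_j(u)=a^j(\log F)^{(j)}(\sigma+iu)$ is a sum of independent centred terms of size $O((a\log p)^jp^{-\sigma})$. The squares of these bounds have sum $O(1)$. By Hoeffding's inequality, $\E\exp(c|f_j(u)|^2)\ll1$. On an interval of length $a$ we have $\sup|f_j|\le a^{-1}\int(|f_j|+|f_{j+1}|)$, so by Jensen's inequality the same bound holds for the supremum when $j\le5$. Thus the bounds in (R1) hold on $[-5U,5U]$ outside an event of probability $L^{O(1)}\exp(-ck^2\ell^2)\le T^{-2}$.

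Where those bounds hold, $\eta$ and $R^2$ change by $o(1)$ when we round to the grid $ak^{-4}\Z$. The interval $[-5U,5U]$ contains $L^{O(1)}$ grid points. Hoeffding's inequality under $\Q$ and \eqref{tilt} give
\begin{equation}\label{expmom}
\E\exp\big(\eta(t)+c_0R(t)^2\big)=\frac aT\,\E_\Q\exp\big(c_0R(0)^2\big)\ll\frac aT.
\end{equation}
High points have $\eta\ge-8k\ell$, and $k\ell=o(k^{4/3})$. So by Markov's inequality, (R2) fails with probability $O(T^{-1}\exp(-ck^{4/3}))$.

Two grid points at a distance between $u_0/2$ and $10U$ both satisfy $|G|\ge L^{-4}/2$ with probability at most $T^{-1}\exp(O(k\ell)-ck^{4/3})$. This follows from \eqref{tilt} and Lemmas \ref{affinity} and \ref{basic}a, and it settles (R3).

For $t\in[0,1]$, the integral in (R4) is $\ll\Omega:=\int_{|u|>U-1}|G(u)|\kappa^*(u)\,du$. Apply Minkowski's inequality in $L^k(\Pp)$ to $\Omega^2$. By \eqref{tilt} and Lemma \ref{basic}c,
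\[
\|\Omega\|_{2k}^2\le\Big(\frac aT\Big)^{1/k}\iint_{|u|,|u'|>U-1}H(u-u')^{1/k}\kappa^*(u)\kappa^*(u')\,du\,du'\ll T^{-1/k}L^{-18}.
\]
Here we used that $\kappa^*$ varies by a bounded factor on intervals of length $U$ in this range. So (R4) fails with probability at most $L^{-k}/T$. This proves the first claim.

By stationarity, all points of $[-2T,2T]$ are regular outside an event of probability $O(e^{-k})$. That interval contains $O(Tk^4/a)$ grid points, so \eqref{expmom} shows that \eqref{G2} fails with negligible probability. Likewise, a high point near $\pm T$ occurs with probability at most $L^{O(k)}/T\le T^{-1/2}$.
\end{proof}

\subsubsection{The shape of a peak}

Set $h=\ell^{-2}$ and $\beta=k/(2ha)$. By \eqref{muj},
\[
\alpha_1:=k/\mu_2\to1,\qquad \alpha_2:=-k\mu_3/\mu_2^2\to2.
\]
Define
\[
\Psi(z_1,z_2)=\alpha_1\big((\Re z_1)^2+\Re z_2\big)+\alpha_2\Re z_1+\tfrac16,\qquad \Xi(t)=\eta(t)-\Psi(Z_1(t),Z_2(t)).
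\]

\begin{lem}\label{shape}
Let $t$ be regular, and let $\tau$ be a high point with $|\tau-t|\le2U$. Write $Z_j=Z_j(\tau)$.

a) If $\Im Z_1=0$, then $|S(t)|\le|G(\tau)|\big(1+O((1+|Z_2|)/k)\big)+O(L^{-2})$.

b) If $|\Im Z_1|\le h$, $\max(|Z_1|,|Z_2|)\le\log k$ and $|G(\tau)|\ge1/2$, then
\[
2k\log|S(t)|\le\Xi(\tau)+o(1),
\]
with equality when $t=\tau$.

c) The function $\Im Z_1(\cdot)$ is strictly increasing on $[\tau-u_0,\tau+u_0]$. Suppose that $|\Im Z_1|\le h$ and $|Z_1|\le\log k$. Then the part of this interval where $|\Im Z_1(\cdot)|\le h$ has length $(1+o(1))/\beta$ and contains a zero of $\Im Z_1(\cdot)$. On that part, $\Xi$, $Z_1(\cdot)$ and $Z_2(\cdot)$ vary by $o(1)$.
\end{lem}

\begin{proof}
We have $\sqrt b\le L$. By (R3) and (R4), the points at distance at least $u_0$ from $\tau$ therefore contribute $O(L^{-2})$ to \eqref{perron}. For $|w|\le k^{-1/3}$, Taylor's theorem, (R1) and the identity $\mu_1=-aL$ give
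\[
G(\tau+aw)N^{iaw}=G(\tau)\exp\big(-\tfrac12\mu_2w^2+\mathcal E(w)\big),
\]
where
\[
\mathcal E(w)=iZ_1w-\tfrac12Z_2w^2-\tfrac i6(\mu_3+Z_3)w^3+\tfrac1{24}(\mu_4+Z_4)w^4+O(k\ell|w|^5).
\]
Let $\langle\cdot\rangle$ denote integration over $|w|\le k^{-1/3}$ against the centred Gaussian density of variance $1/\mu_2$. Since $\mu_2=a^2b$,
\begin{equation}\label{local}
|S(t)|=\sigma|G(\tau)|\,\big|\big\langle e^{\mathcal E(w)}\kappa(\tau-t+aw)\big\rangle\big|+O(L^{-2}).
\end{equation}
By (R2), all the $Z_j$ are at most $k^{2/3}$ in modulus.

a) Here $\Re\mathcal E=-\frac12w^2\Re Z_2+\frac16w^3\Im Z_3+O(kw^4)$, and each term is $O(1)$. Consequently
\[
|e^{\mathcal E}|=1+\tfrac16w^3\Im Z_3+O\big(|Z_2|w^2+kw^4+k^{4/3}w^6\big).
\]
The odd term integrates to zero, and $\sigma|\kappa|\le1+1/N$.

b) Now $\mathcal E=O(1)$ and $\langle|\mathcal E|^3\rangle=o(1/k)$. Expanding $e^{\mathcal E}$ to second order, we find
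\[
\langle e^{\mathcal E}\rangle=1-\frac{Z_2+Z_1^2}{2\mu_2}+\frac{\mu_3Z_1}{2\mu_2^2}+\frac{\mu_4}{8\mu_2^2}-\frac{5\mu_3^2}{24\mu_2^3}+o\Big(\frac1k\Big).
\]
The last two explicit terms add up to $-(1+o(1))/12k$. So $2k\log|\langle e^{\mathcal E}\rangle|=-\Psi(Z_1,Z_2)+o(1)$. Moreover
\[
\kappa(\tau-t+aw)=\frac{1+\vartheta aw+O(a^2w^2+U/N)}{\sigma+i(\tau-t)},
\]
with $|\vartheta|\le2$ independent of $w$. Finally $a\langle we^{\mathcal E}\rangle\ll a(\log k)/k=o(1/k)$. Inserting these estimates in \eqref{local} proves the claim.

c) On the given interval, (R1) and (R2) give $Z_2(\cdot)\ll k^{2/3}\ell=o(k)$. Hence
\[
Z_1'=i(\mu_2+Z_2(\cdot))/a=(i+o(1))k/a,
\]
which proves the first assertions. On the part in question, $\eta$, $Z_1(\cdot)$ and $Z_2(\cdot)$ vary by $O(h^2)$, $O(h)$ and $O(h\ell)$ respectively. Since $\log k\le\ell$, the variation of $\Xi$ is $O(1/\ell)$.
\end{proof}

Let $\cP(y)$ be the number of $\tau\in[-T,T]$ with $\Im Z_1(\tau)=0$ and $\Xi(\tau)>y$. We call these points \emph{$y$-peaks}. On $\cG$, the inequality $\eta(\tau)\ge-\log k-O(1+R(\tau))$ implies, by \eqref{G2}, that
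\begin{equation}\label{small}
R(\tau)\ll(\log k)^{3/4}\qquad\text{and}\qquad|G(\tau)|\ge1/2.
\end{equation}
In particular \eqref{small} holds at every $y$-peak.

\begin{prop}\label{reduction}
Fix $\eps>0$. On the event $\cG$ we have $\sup_{|t|\le T}|S(t)|\le1+o(1)$, and
\[
\cP(y-\eps)=0\ \Longrightarrow\ \sup_{|t|\le T}2k\log|S(t)|\le y\ \Longrightarrow\ \cP(y+\eps)=0.
\]
\end{prop}

\begin{proof}
The second implication follows from Lemma \ref{shape}b with $t=\tau$.

Suppose that $|t|\le T$ and $2k\log|S(t)|>y$, so that $|S(t)|\ge1/2$. By \eqref{perron} and (R4), there is a high point within $U$ of $t$. By (R3), the maximum of $\eta$ on $[t-4U,t+4U]$ is attained at an interior point $\tau$ with $|\tau-t|\le2U$. Thus $\Im Z_1(\tau)=0$. Also $|\tau|\le T$, since no high point is near $\pm T$.

Lemma \ref{shape}a gives $\eta(\tau)\ge y-O(1+R(\tau))$, and so \eqref{small} holds. The same estimate and \eqref{G2} give $|S(t)|\le1+o(1)$. Lemma \ref{shape}b gives $\Xi(\tau)\ge y-o(1)$, which proves the first implication.
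\end{proof}

\subsection{Counting the peaks}

Let $\cA(t)$ be the event that
\[
\Xi(t)>y,\qquad|\Im Z_1(t)|\le h,\qquad\max(|Z_1(t)|,|Z_2(t)|)\le\log k.
\]
On $\cA(t)$ we have $e^{\eta(t)}\ge k^{-5}$. Let $1\le\nu\le T/2$; only $\nu=1$ is needed for Theorem \ref{main}. Call a tuple $\mathbf t\in[-\nu T,\nu T]^r$ \emph{separated} if $|t_i-t_j|>a$ for all $i\ne j$, and \emph{good} if $t_i-t_j\notin\cB$ for all $i\ne j$. Good tuples are separated. Put
\[
\cN_r=\cN_r(y)=\beta^r\int_{\mathbf t\text{ separated}}\prod_{i\le r}\one_{\cA(t_i)}\,d\mathbf t=\cN_r^++\cN_r^-,
\]
where $\cN_r^+$ is the contribution of the good tuples. Let $\cF$ be the $\sigma$-field generated by the $X(p)$ with $p\le P$.

\subsubsection{The good tuples}

\begin{prop}\label{good}
For every fixed $r$, we have $\nu^{-r}\E[\cN_r^+\mid\cF]\to e^{-rx}$ in probability.
\end{prop}

\begin{proof}
Consider the vector
\[
\mathbf Z(t)=\big(\log|F(\sigma+it)|-V,\ Z_1(t),\ Z_2(t)\big)\in\R\times\mathbb C^2.
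\]
Write it as $\mathbf Z^{\le}(t)+\mathbf Z^>(t)$, according to whether $p\le P$ or $p>P$, with each part having $\Q$-mean zero at $t=0$. Let $W^>$ be the analogue of $W$ for the primes $p>P$. By \eqref{tilt},
\[
\one_{\cA(t)}=\frac aT\,W(t)W^>(t)f(\mathbf Z(t)),\qquad\text{where } f(\mathbf Z(t))=e^{-\eta(t)}\one_{\cA(t)}.
\]
Since $\Psi$ is convex, $f$ is log-concave. Also $0\le f\le k^5$.

\emph{The large primes.} For $0<k_i\le k$, expansion of the Euler factors gives
\begin{equation}\label{factor}
\log\E\prod_{p>P}\prod_{i\le r}|1-X(p)p^{-\sigma-it_i}|^{-2k_i}=\sum_{p>P}\Big|\sum_{i\le r}k_ip^{-\sigma-it_i}\Big|^2+O(k^3P^{-1/2}).
\end{equation}
Let $\mathbf t$ be good. By \eqref{factor} and Lemma \ref{basic}b, $\E\prod_iW^>(t_i)=1+o(1)$.

Let $\widetilde\Q$ be the probability measure with density proportional to $\prod_iW^>(t_i)$. Under $\widetilde\Q$, the $X(p)$ with $p>P$ are independent, with densities
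\[
1+2k\Re\sum_iX(p)p^{-\sigma-it_i}+O(k^2/p).
\]
We compute the mean and covariance of $(\mathbf Z^>(t_i))_{i\le r}$ from this formula. The terms involving two different $t_i$ are negligible by Lemma \ref{basic}b. The error terms and the prime powers contribute $O(k^2P^{-1/3})$. In the mean, the diagonal terms cancel against the centring. So, up to negligible errors, the mean and covariance are those of $r$ independent copies of $\mathbf g=(\Re g_0,g_1,g_2)$. Here the $g_j$ are jointly circular complex Gaussians with
\[
\E g_i\overline{g_j}=(-1)^{i+j}s_{i+j},\qquad s_j=\sum_{p>P}\frac{(a\log p)^j}{p^{1+a}}.
\]
We have $s_0\sim v$, and $s_j\to(j-1)!$ for $j\ge1$. Thus $(v^{-1/2}\Re g_0,g_1,g_2)$ has a non-degenerate limit, whose first coordinate has variance $1/2$ and is independent of the others.

We now use Bentkus' theorem \cite{Be}. Let $Y_p$ be independent centred vectors in $\R^d$ whose sum has invertible covariance $\Sigma$. The theorem states that the sum and the Gaussian vector with covariance $\Sigma$ give every convex set the same probability, up to an error $O_d(\sum\E|\Sigma^{-1/2}Y_p|^3)$. In our case this error is $O(P^{-1/3})$. Changing the mean and covariance negligibly moves the Gaussian law negligibly in total variation. The level sets of $\prod_if$ are convex, and $(k/h)f\le k^7$. Hence, uniformly for good $\mathbf t$,
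\[
\Big(\frac kh\Big)^r\E_{\widetilde\Q}\Big[\prod_if(\mathbf Z(t_i))\Bigm|\cF\Big]=\prod_i\Pi(\mathbf Z^\le(t_i))+o(1),\qquad \Pi(\mathbf x):=\frac kh\,\E f(\mathbf x+\mathbf g).
\]
It follows that
\begin{equation}\label{goodint}
\nu^{-r}\E[\cN_r^+\mid\cF]=(1+o(1))\int_{\mathbf t\text{ good}}\Big(\prod_i\Pi(\mathbf Z^\le(t_i))+o(1)\Big)\prod_i\frac{W(t_i)\,dt_i}{2\nu T}.
\end{equation}

\emph{The Gaussian integral.} Let $\phi$ be the density of $\mathbf g$. Replace the variable $z_0$ by $\xi=2kz_0+\log a-\Psi(z_1,z_2)$. Then
\[
\Pi(\mathbf x)=\frac1{2h}\int_y^\infty e^{-\xi}\iint_{\substack{|z_1|,|z_2|\le\log k\\|\Im z_1|\le h}}e^{-\Psi(z_1,z_2)}\phi(\mathbf z-\mathbf x)\,dz_1\,dz_2\,d\xi.
\]
We have $\phi(\mathbf z)\ll v^{-1/2}\exp(-c|z_1|^2-c|z_2|^2)$ and $e^{-y}\asymp\sqrt v$. Therefore
\begin{equation}\label{Pibound}
\Pi(\mathbf x)\ll\exp\big(O(|x_1|+|x_2|)\big).
\end{equation}
In the limit, $\Im g_1$, $\Re g_1$ and $\Re(g_2+2g_1)$ are independent, with variances $\frac12$, $\frac12$ and $1$. Suppose that $x_0=o(\sqrt v)$ and $x_1,x_2\to0$. Since $z_0\to0$ for bounded $\xi-y$, dominated convergence gives
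\begin{equation}\label{Pilimit}
\Pi(\mathbf x)\sim e^{-y}\cdot\frac1{\sqrt{\pi v}}\cdot\frac1{\sqrt\pi}\cdot\frac1{\sqrt2}\cdot e^{1/2}\cdot e^{-1/6}=e^{-x}.
\end{equation}

\emph{The small primes.} Under $\Q$, the two complex coordinates of $\mathbf Z^\le(0)$ are subgaussian with parameter $O(a\log P)=o(1)$. We claim that the real coordinate has variance $o(v)$.

The primes $4k^2<p\le P$ contribute $O(\log\omega)$ to this variance. For $p\le4k^2$, write $X(p)=e^{i\theta}$ with $|\theta|\le\pi$. Then
\[
\psi(\theta):=\log\frac{|1-p^{-\sigma}e^{i\theta}|}{1-p^{-\sigma}}\asymp p^{-\sigma}\theta^2.
\]
The density of $\theta$ is proportional to $e^{-2k\psi(\theta)}$, and $kp^{-\sigma}\gg1$. So $\E_\Q\psi^2\ll k^{-2}$, and these primes contribute $O(1)$ in total. This proves the claim.

By \eqref{Pibound}, \eqref{Pilimit} and stationarity,
\[
\E\int_{-\nu T}^{\nu T}\big|\Pi(\mathbf Z^\le(t))-e^{-x}\big|\frac{W(t)\,dt}{2\nu T}=\E_\Q\big|\Pi(\mathbf Z^\le(0))-e^{-x}\big|\to0.
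\]
Together with Lemma \ref{lln}, this shows that the integral in \eqref{goodint}, taken over all tuples, tends to $e^{-rx}$ in probability. Finally, $\Pi\le k^7$, and by Lemma \ref{lln} again,
\[
\E\iint_{t-t'\in\cB}\frac{W(t)W(t')}{(2\nu T)^2}\,dt\,dt'\le\frac{|\cB|\,T^{o(1)}}{T}\le T^{-1/2}.
\]
So the tuples that are not good contribute $o(1)$ in probability.
\end{proof}

\subsubsection{The remaining tuples}

\begin{lem}\label{bad}
a) We have $\E\cN_2^-\le\nu e^{O(\Theta)}$.

b) If $\nu=1$, then under the hypotheses of Theorem \ref{main}, $\E[\cN_r^-\mid\cF]\to0$ in probability for every fixed $r$.
\end{lem}

\begin{proof}
Given a separated tuple, join $i$ and $j$ when $t_i-t_j\in\cB$. Since $e^{\eta(t)}\ge k^{-5}$ on $\cA(t)$,
\[
\prod_i\one_{\cA(t_i)}\le k^{5r}\prod_{\mathcal C}\prod_{i\in\mathcal C}e^{\eta(t_i)/|\mathcal C|},
\]
where $\mathcal C$ runs over the connected components. By \eqref{factor} and Lemma \ref{basic}b, the conditional expectation of the right side factorises over the components, up to a factor $1+o(1)$. Hence
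\begin{equation}\label{clusters}
\E[\cN_r^-\mid\cF]\ll k^{5r}\sum_{\substack{m_1+\dots+m_j=r\\ \max m_i\ge2}}I_{m_1}\cdots I_{m_j},\qquad I_m=\beta^m\int\E\Big[\prod_{i\le m}e^{\eta(t_i)/m}\Bigm|\cF\Big]d\mathbf t,
\end{equation}
the last integral being over connected separated $m$-tuples.

By \eqref{tilt}, $\E I_1=\nu k/h$. For $m\ge2$ put $\alpha=1/\binom m2$. H\"older's inequality and \eqref{tilt} give
\[
\E\prod_{i\le m}e^{\eta(t_i)/m}=\E\prod_{i<j}|G(t_i)G(t_j)|^{k\alpha}\le\frac aT\prod_{i<j}H(t_i-t_j)^\alpha.
\]
Keep only the edges of a spanning tree and integrate. We obtain $\E I_m\ll\nu(k/h)(\beta\cI_\alpha)^{m-1}$.

As $\beta\le L^2$, part a) follows from Proposition \ref{periods}. In the setting of b), the same proposition shows that $\E I_m$ is negligible for $m\ge2$. So, with probability $1-o(1)$, we have $I_1\le k^3$ and $I_m\le k^{-10r}$ for $2\le m\le r$. Now apply \eqref{clusters}.
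\end{proof}

\subsection{Concluding the proof of Theorem \ref{main}}

Take $\nu=1$. By Proposition \ref{good} and Lemma \ref{bad}b,
\[
\E[\cN_r\mid\cF]\to e^{-rx}\quad\text{in probability, for every }r.
\]
We first check that the complement of $\cG$ does not affect this. Choosing the points $t_i$ one at a time shows that $\cN_{2r}\ge(\cN_1-4ra\beta)^{2r}$ whenever $\cN_1\ge4ra\beta$. As $a\beta\le k^2$, we get
\[
\cN_r^2\le\cN_1^{2r}\ll k^{4r}+\cN_{2r}.
\]
By Lemma \ref{regular} and Markov's inequality, $\Pp(\cG^c\mid\cF)\le k^{-5r}$ with probability $1-o(1)$. Cauchy--Schwarz now gives $\E[\cN_r\one_{\cG^c}\mid\cF]\to0$ in probability.

Next we work on $\cG$, with $\eps>0$ fixed. By (R3) and Lemma \ref{shape}c, distinct peaks are more than $3U$ apart. By Lemma \ref{shape}c and \eqref{small}, each $(y+\eps)$-peak lies in an interval of length $(1+o(1))/\beta<a$, contained in $[-T,T]$, on which $\cA(t)$ holds. Conversely, every $t\in[-T,T]$ for which $\cA(t)$ holds lies in the corresponding interval around a $(y-\eps)$-peak. Writing $(n)_r=n(n-1)\cdots(n-r+1)$, we deduce that
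\[
(1-o(1))\big(\cP(y+\eps)\big)_r\le\cN_r(y)\le(1+o(1))\big(\cP(y-\eps)\big)_r.
\]
This holds for every $x$ and $\eps$. Hence
\[
\E\big[(\cP(y))_r\one_\cG\bigm|\cF\big]\to e^{-rx}\quad\text{in probability, for every }r\ge0.
\]
Bonferroni's inequalities show that $\Pp(\cP(y)=0,\ \cG\mid\cF)\to\exp(-e^{-x})$ in probability. Taking expectations, $\Pp(\cP(y)=0)\to\exp(-e^{-x})$.

Proposition \ref{reduction} now gives \eqref{target}, which is \eqref{gumbel}. Formula \eqref{asymp} follows, since $\sigma\sqrt{2\pi b}\sim L\sqrt{\pi/2k}$ and $\log(a\sqrt v)=o(k)$. \qed

\subsection{Proof of Theorem \ref{second}}

Only the first claim of Proposition \ref{periods} is used here. The upper bound follows from Lemma \ref{regular} and the first assertion of Proposition \ref{reduction}, because $a^{1/2k}\to1$.

For the lower bound, take $x=0$ and $\nu=e^{B\Theta}$, where $B$ is a large constant. This is allowed because $\Theta=o(\log T)$. We have
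\[
\cN_1^2\le\cN_2^++\cN_2^-+2a\beta\,\cN_1.
\]
If $B$ is large enough, then $a\beta=o(\nu)$, and $\E\cN_2^-=o(\nu^2)$ by Lemma \ref{bad}a. By Proposition \ref{good}, the conditional mean of $\cN_1/\nu$ tends to $1$ and its conditional variance tends to $0$, both in probability. So $\cN_1\ge\nu/2$ with probability $1-o(1)$.

By Lemma \ref{regular}, the irregular points contribute $O(\beta\nu e^{-k})=o(\nu)$ to $\E\cN_1$. Hence, with probability $1-o(1)$, the event $\cA(t)$ holds at some regular $t\in[-\nu T,\nu T]$. At that point Lemma \ref{shape}b gives $|S(t)|\ge1-o(1)$. Thus
\begin{equation}\label{longer}
\cS(N,\nu T)\ge(1-o(1))\sqrt{\frac{2k}\pi}\,\frac{\cM}{L}.
\end{equation}

Apply \eqref{longer} with $T'=Te^{-2B\Theta}$ in place of $T$, marking the corresponding parameters with a prime. Then $T'$ satisfies \eqref{range}, and we have $k'\sim k$, $\Theta'\sim\Theta$ and $\nu'T'\le T$. Using $(k',a')$ as a competitor in \eqref{Mdef} shows that $\log\cM\le\log\cM'+B\Theta/k'$. Finally, by \eqref{sizes},
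\[
\Theta/k\ll(\log T)^{5/4}(\ell/L)^{3/2}+\ell^{-2},
\]
and the theorem follows. \qed

\end{document}
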